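\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Kb}{\overline K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Curvatures modulo primes and B\'ezivin's $q$-analogue of Grothendieck's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

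\begin{abstract}
B\'ezivin's $q$-analogue of Grothendieck's $p$-curvature conjecture predicts that a linear $q$-difference equation over a number field has a basis of rational solutions if almost all of its reductions modulo primes do. Di Vizio proved the statement with the primes replaced by certain prime powers. We prove the conjecture modulo primes, in any rank, for all equations whose singularities contain no resonant configuration, which is an explicit arrangement of points differing by torsion modulo $q^{\Z}$. This covers generic singularities and all basic hypergeometric equations. For these equations we also show that the curvatures modulo primes determine the generic Galois group. Further, we prove the conjecture for all triangular systems. The case of irreducible equations of rank at least two with resonant singularities is left open.
\end{abstract}

\maketitle

\section{Introduction}

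This paper is concerned with a local--global principle for linear $q$-difference equations over number fields. Modulo a prime the number $q$ becomes a root of unity, and the equation gives rise to a finite product of matrices, its curvature. We recover the singularities of the equation from the poles of these finite products. In this way we prove B\'ezivin's $q$-analogue of Grothendieck's conjecture outside an explicit exceptional class.

Let $K$ be a number field and let $q\in K^\times$ be not a root of unity. For $A\in\GL_r(K(x))$ we consider the system
\begin{align}\label{eq:system}
Y(qx)=Y(x)A(x),
\end{align}
and call it \emph{trivial} if it has a solution $Y\in\GL_r(K(x))$. For a finite place $v$ of $K$ we denote the residue field by $k_v$. For all but finitely many $v$ the number $q$ reduces to an element of $k_v^\times$, of order $\kappa_v$ say, and $A$ reduces to an element of $\GL_r(k_v(x))$. The \emph{curvature} at $v$ is then
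\begin{align*}
\psi_v=A(x)A(qx)\cdots A(q^{\kappa_v-1}x) \bmod v .
\end{align*}
By Hilbert's Theorem 90, the reduction of \eqref{eq:system} has a solution in $\GL_r(k_v(x))$ if and only if $\psi_v$ is the identity matrix $I$. The following problem goes back to B\'ezivin \cite{Bez}; see also the discussion in \cite{DV}.

\begin{conjecture}\label{conj}
If $\psi_v=I$ for all but finitely many $v$, then \eqref{eq:system} is trivial.
\end{conjecture}

In \cite{DV}, Di Vizio proves triviality under a stronger hypothesis: the product defining $\psi_v$ should be congruent to $I$ modulo $v^{\ell_v}$, where $\ell_v=\ord_v(q^{\kappa_v}-1)$. She also describes the generic Galois group by the curvatures modulo $v^{\ell_v}$, in analogy with a conjecture of Katz \cite{Katz}. Di Vizio and Hardouin \cite{DVH} extend these results to other base fields. The proof in \cite{DV} applies a rationality criterion of Borel--Dwork type to a formal solution, and the exponents $\ell_v$ enter through the denominators of that solution. The places with $\ell_v>1$ are the Wieferich places of $q$, and we know of no unconditional estimate which allows one to discard them in this argument.

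Our results use only the curvatures modulo $v$. To state them, we set
\begin{align*}
E=\Kb^\times/q^{\Z},
\end{align*}
and write $[a]$ for the class of $a$. The torsion subgroup of $E$ is isomorphic to $(\Q/\Z)^2$. A subgroup of $E$ isomorphic to $\Q/\Z$ will be called a \emph{line}. A non-empty finite set $S\subset E$ is \emph{resonant} if, for every $s\in S$ and every line $C$, the coset $sC$ contains a second point of $S$. Such a set has at least four points, and each of its points differs by torsion from at least three others (Lemma \ref{lem:count}).

We attach to \eqref{eq:system} a finite set $\Sing(A)\subset E$ of non-apparent singularities (see Definition \ref{def:sing}). It is contained in the set of classes of the non-zero poles of $A$ and $A^{-1}$. Below, density always means Dirichlet density.

\begin{theorem}\label{main1}
Assume that $\psi_v=I$ for a set of places $v$ of density one. Then either \eqref{eq:system} is trivial or $\Sing(A)$ is resonant.
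\end{theorem}

In particular, Conjecture \ref{conj} holds whenever no two distinct classes of poles of $A^{\pm1}$ differ by torsion. For triangular systems no condition on the singularities is needed.

\begin{theorem}\label{main2}
Assume that $A$ is triangular and that $\psi_v=I$ for a set of places $v$ of density one. Then \eqref{eq:system} is trivial.
\end{theorem}

Both theorems are cases of Theorem \ref{thm:general} below. Together they imply the conjecture for every scalar equation
\begin{align}\label{eq:scalar}
a_r(x)y(q^rx)+\cdots+a_1(x)y(qx)+a_0(x)y(x)=0 \qquad (a_i\in K[x],\ a_0a_r\neq0)
\end{align}
in which $a_0$ or $a_r$ has at most three non-zero roots (Corollary \ref{cor:scalar}). The basic hypergeometric equations of all orders and the $q$-Heun equation are of this form.

As an application we remove the exponents $\ell_v$ from Di Vizio's description of the generic Galois group, again in the absence of resonance. The terminology is recalled in Section \ref{sec:galdef}.

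\begin{theorem}\label{main3}
Assume that $\Sing(A)$ has no resonant subset. Then the generic Galois group of \eqref{eq:system} is the smallest algebraic subgroup of $\GL_r$ over $K(x)$ whose reduction modulo $v$ contains $\psi_v$ for all but finitely many $v$.
\end{theorem}

The proofs involve no height estimates. We first concentrate the singularities in each $q^{\Z}$-orbit at one point, and then choose places at which a given singular orbit does not merge with any other. Several ingredients come from earlier work. The invariant of an orbit that we use is a variant of those of van Hoeij \cite{vH}, and the removal of apparent singularities is treated in \cite{ABvH,AB}. For ordinary recurrences, Cluzeau and van Hoeij \cite{CvH} compare such local data with the $p$-curvature. The additive invariants in Section \ref{sec:additive} are a form of the $q$-discrete residues of Chen and Singer \cite{CS}. Our choice of places is an argument of the kind used by Schinzel \cite{Sch} and Perucca \cite{Per}, and we claim no novelty for equations of rank one.

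The paper is organized as follows. In Section \ref{sec:sing} we define the singular set and determine how its points can merge modulo a prime. From this we derive an inequality between the singularities of a system with vanishing curvatures (Theorem \ref{thm:ineq}). Section \ref{sec:proofs} contains the proofs of Theorems \ref{main1} and \ref{main2}. In Section \ref{sec:galois} we prove Theorem \ref{main3} and describe the case of Conjecture \ref{conj} which remains open.

\section{Singularities and their reductions}\label{sec:sing}

\subsection{Definitions}

In this subsection, we pass from systems to modules and define the singular set.

Let $F$ be $\Kb$ or a finite extension of $K$, and let $\sigma$ be the automorphism $f(x)\mapsto f(qx)$ of $F(x)$. By a \emph{module} over $F(x)$ we mean a finite-dimensional $F(x)$-vector space $M$ with a bijective $\sigma$-semilinear map $\Sigma$. A basis $e=(e_1,\ldots,e_r)$ determines a matrix $A$ by $\Sigma e=eA$, and then
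\begin{align*}
\Sigma^ne=eA(x)A(qx)\cdots A(q^{n-1}x)\qquad(n\ge1).
\end{align*}
The basis $eP$ gives the matrix $P(x)^{-1}A(x)P(qx)$. We call $M$ \emph{trivial} if it has a basis fixed by $\Sigma$. This is the case if and only if \eqref{eq:system} is trivial, a fixed basis being $eY^{-1}$. Since $\Sigma$ is linear over the constants, a module $M$ over $K(x)$ is trivial if and only if $M\otimes_K\Kb$ is.

A module over $\Kb(x)$ is defined over $L(x)$ for some number field $L$. We say that it has \emph{vanishing curvatures} if, for some such $L$, we have $\psi_w=I$ for a set of places $w$ of $L$ of density one. This property is preserved when $L$ is enlarged. It does not depend on the basis, because a change of basis conjugates all but finitely many $\psi_w$. A basis adapted to a submodule makes $A$ block triangular, so the property passes to submodules and quotients.

Let $k$ be any field, $B\in\GL_r(k(x))$ and $a\in k$. We denote by $\nu_a(B)$ the least integer $n\ge0$ such that $(x-a)^nB$ and $(x-a)^nB^{-1}$ have no pole at $a$. Clearly
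\begin{align}\label{eq:nu}
\nu_a(B^{-1})=\nu_a(B),\qquad \nu_a(BB')\le\nu_a(B)+\nu_a(B'),\qquad \nu_a(B(cx))=\nu_{ca}(B)
\end{align}
for $c\in k^\times$. In particular, multiplication on either side by a matrix $B'$ with $\nu_a(B')=0$ does not change $\nu_a(B)$.

\begin{definition}\label{def:sing}
Let $M$ be a module with matrix $A$. For $a\in\Kb^\times$ we set
\begin{align}\label{eq:nuM}
\nu_M([a])=\nu_a\big(A(q^{-n}x)A(q^{-n+1}x)\cdots A(q^nx)\big)\qquad(n\gg0),
\end{align}
and we define the \emph{singular set} by
\begin{align*}
\Sing(M)=\Sing(A)=\{s\in E\mid \nu_M(s)>0\}.
\end{align*}
\end{definition}

The points $q^na$ are distinct, so $\nu_{q^na}(B)=0$ for any fixed $B$ and all large $|n|$. Hence \eqref{eq:nuM} is independent of $n\gg0$ and of the representative $a$. It is also independent of the basis, since a change of basis multiplies the product by $P(q^{-n}x)^{-1}$ on the left and by $P(q^{n+1}x)$ on the right.

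\begin{remark}\label{rem:constructions}
Using an adapted basis, we see that $\Sing(N)\subset\Sing(M)$ for every subquotient $N$ of $M$. Likewise the dual of $M$ has the same singular set as $M$, and the singular sets of $M\oplus M'$ and $M\otimes M'$ are contained in $\Sing(M)\cup\Sing(M')$.
\end{remark}

The following lemma removes all apparent singularities at once.

\begin{lemma}\label{lem:normal}
Let $M$ be a module over $\Kb(x)$, and let $a_1,\ldots,a_m$ represent the distinct classes in $\Sing(M)$. Then $M$ has a basis whose matrix $A$ satisfies $\nu_{a_i}(A)=\nu_M([a_i])$ for all $i$, and $\nu_a(A)=0$ for all other $a\in\Kb^\times$.
\end{lemma}

\begin{proof}
Let $R=\Kb[x,x^{-1}]$, and let $\cO_a$ be its local ring at $a\in\Kb^\times$. Start with any basis, and let $\Lambda$ be its $R$-span and $\Lambda_a$ its $\cO_a$-span. We have $\sigma(\cO_{qa})=\cO_a$, and the matrix of this basis has $\nu_a=0$ if and only if
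\begin{align}\label{eq:lattice}
\Sigma\Lambda_{qa}=\Lambda_a .
\end{align}
Since $R$ is a principal ideal domain, we may replace finitely many $\Lambda_a$ by arbitrary $\cO_a$-lattices in $M$, and the resulting family again comes from a basis.

The equality \eqref{eq:lattice} fails at only finitely many points. Choose a representative $a$ for each class containing such a point, taking $a=a_i$ for the singular classes. Choose $N\ge1$ such that \eqref{eq:lattice} holds at $q^na$ for all $|n|\ge N$. Now replace $\Lambda_{q^na}$ by
\begin{align*}
\Sigma^{N-n}\Lambda_{q^Na}\quad(1\le n\le N),\qquad \Sigma^{-N-n}\Lambda_{q^{-N}a}\quad(-N\le n\le0).
\end{align*}
Then \eqref{eq:lattice} holds at $q^na$ for every $n\neq0$. Let $A$ be the matrix of the new basis. All factors in \eqref{eq:nuM} other than $A(x)$ have $\nu_a=0$, and therefore $\nu_a(A)=\nu_M([a])$.
\end{proof}

\subsection{Lines and resonant sets}

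In this subsection, we collect two elementary facts about the group $E$.

Let $E[N]\cong(\Z/N\Z)^2$ be the $N$-torsion of $E$. For a line $C$, the group $C[N]=C\cap E[N]$ is cyclic of order $N$. Every cyclic subgroup of order $N$ arises in this way. Indeed, in $(\Q/\Z)^2$ it has a generator $(a/N,b/N)$ with coprime integers $a$ and $b$, and this generator lies on the line $\{(at,bt)\mid t\in\Q/\Z\}$. The number of these subgroups is
\begin{align*}
c(N)=N\prod_{\ell\mid N}\Big(1+\frac1\ell\Big),
\end{align*}
where $\ell$ runs over primes. For $t\in E$ we set $\pi(t)=1/c(n)$ if $t$ has finite order $n$, and $\pi(t)=0$ otherwise. Since $\GL_2(\Z/N\Z)$ permutes the cyclic subgroups of any given order in $E[N]$ transitively, an element $t\in E[N]$ lies in exactly $\pi(t)c(N)$ of the groups $C[N]$.

\begin{lemma}\label{lem:count}
If $S$ is resonant and $s\in S$, then $\sum_{t\in S\setminus\{s\}}\pi(t/s)\ge1$. In particular, at least three of these ratios $t/s$ are torsion, and the resonant sets with four points are the cosets of $E[2]$.
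\end{lemma}

\begin{proof}
Choose $N$ such that $E[N]$ contains all the torsion ratios $t/s$. Every $C[N]$ contains a ratio with $t\ne s$, and averaging over these subgroups gives the inequality. We have $c(2)=3$ and $c(n)>3$ for $n>2$, and every line contains a point of order two. This gives the remaining statements.
\end{proof}

\begin{lemma}\label{lem:radon}
Let $f:E\to\Kb$ have finite support. If $\sum_{t\in sC}f(t)=0$ for every $s\in E$ and every line $C$, then $f=0$.
\end{lemma}

\begin{proof}
We can treat each coset of the torsion subgroup separately. After a translation we may thus assume that $f$ is supported on some $E[N]$. Every character $\chi$ of $E[N]$ is trivial on a cyclic subgroup of order $N$, that is, on some $C[N]$. Summing over the cosets of $C[N]$, we get $\sum_tf(t)\chi(t)=0$. As this holds for all $\chi$, the function $f$ vanishes.
\end{proof}

\subsection{Choice of places}

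At a place $w$ the group $E$ is replaced by the cyclic group $k_w^\times/\langle q\rangle$, so that some classes necessarily merge. In this subsection, we show that they can be made to merge exactly along any prescribed line.

We use the following standard fact of Kummer theory (see, e.g., \cite{PS}). Let $\ell$ be a prime, and let $b_1,\ldots,b_s$ be multiplicatively independent elements of a number field $L$. Then there is a constant $\delta>0$ such that
\begin{align}\label{eq:kummer}
\big[L(\mu_{\ell^m},b_1^{1/\ell^m},\ldots,b_s^{1/\ell^m}):L\big]\ge\delta\,\ell^{(s+1)m}\qquad(m\ge1).
\end{align}

\begin{proposition}\label{prop:places}
Let $T\subset\Kb^\times$ be a finite set and $C$ a line. Every sufficiently large number field $L$ has a set of places $w$ of positive density such that, for all $\beta\in T$,
\begin{align*}
(\beta\bmod w)\in\langle q\rangle\subset k_w^\times\quad\Longleftrightarrow\quad[\beta]\in C .
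\end{align*}
\end{proposition}

\begin{proof}
Choose $N$ such that $E[N]$ contains all the torsion classes $[\beta]$ with $\beta\in T$. We impose one condition on $w$ for each prime $\ell$ in a finite set.

Let $\ell^k$ be the exact power of a prime $\ell\mid N$ in $N$. Choose $\rho$ with $\rho^{\ell^k}=q$, and a primitive $\ell^k$-th root of unity $\zeta$. Their classes form a basis of $E[\ell^k]$ over $\Z/\ell^k\Z$. Hence $C[\ell^k]$ is generated by the class of an element
\begin{align*}
\gamma=\rho^{\ell^j}\zeta^b\qquad(0\le j\le k),
\end{align*}
where $\ell\nmid b$ if $j\ge1$. Note that $\gamma$ is not a root of unity. The condition for $\ell$ is:
\begin{enumerate}
\item[(a)] the order of $\gamma$ modulo $w$ is prime to $\ell$.
\end{enumerate}
Next let $\beta\in T$ have a non-torsion class, so that $q$ and $\beta$ are multiplicatively independent. We assign distinct primes $\ell\nmid N$ to these elements $\beta$. The condition for such a prime is:
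\begin{enumerate}
\item[(b)] for some $m$, the element $q$ is an $\ell^m$-th power modulo $w$ and $\beta$ is not.
\end{enumerate}
Let $L\supset K$ be any number field containing $T$, all the elements $\rho$ and $\zeta$, and $\mu_\ell$ for all the primes $\ell$ chosen above.

We first show that the conditions hold simultaneously on a set of positive density. For (a), set $F_m=L(\mu_{\ell^m},\gamma^{1/\ell^m})$. If $\mu_{\ell^{m+1}}\subset F_m$ for all $m\ge1$, then $[F_{m+1}:F_m]\le\ell$ for all $m$, contrary to \eqref{eq:kummer}. So for some $m$ the field $L_\ell=F_m(\mu_{\ell^{m+1}})$ has a non-trivial automorphism $g_\ell$ over $F_m$. Apart from finitely many exceptions, a place $w$ with Frobenius conjugate to $g_\ell$ has the following properties: $\ell^m$ exactly divides $\#k_w^\times$, and $\gamma$ is an $\ell^m$-th power in $k_w$. This gives (a).

For (b), the estimate \eqref{eq:kummer} shows that for large $m$ the field $L_\ell=L(\mu_{\ell^m},q^{1/\ell^m},\beta^{1/\ell^m})$ has a non-trivial automorphism $g_\ell$ over $L(\mu_{\ell^m},q^{1/\ell^m})$. All but finitely many places with Frobenius conjugate to $g_\ell$ satisfy (b).

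Since $\mu_\ell\subset L$, each $L_\ell/L$ is a Galois extension of $\ell$-power degree. These extensions are therefore linearly disjoint, and the Chebotarev density theorem gives a set of positive density on which all the conditions hold. We remove from it the places dividing $N$ and those at which $q$ or an element of $T$ is not a unit.

Let $w$ be in this set. If $[\beta]$ is not torsion, then $[\beta]\notin C$, and (b) shows that $\beta\notin\langle q\rangle$ modulo $w$. It remains to prove that the reduction map $E[N]\to k_w^\times/\langle q\rangle$ has kernel $C[N]$. We check this on each $E[\ell^k]$.

Let $\bar\rho$ be the $\ell$-primary component of $\rho\bmod w$. The image of $E[\ell^k]$ is an $\ell$-group, so it is identified with $\langle\bar\rho,\zeta\rangle/\langle\bar\rho^{\,\ell^k}\rangle$. Condition (a) says that $\bar\rho^{\,\ell^j}=\zeta^{-b}$, and in particular $[\gamma]$ lies in the kernel. If $j=0$, then $\bar\rho\in\langle\zeta\rangle$ and the image is $\langle\zeta\rangle$. If $j\ge1$, then $\bar\rho$ has order $\ell^{k+j}$ and $\zeta\in\langle\bar\rho\rangle$. In both cases the image has order $\ell^k$. Hence the kernel has order $\ell^k$, and it equals $C[\ell^k]$.
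\end{proof}

\subsection{An inequality between singularities}

We now compare the poles of the factors of a curvature.

\begin{theorem}\label{thm:ineq}
Let $M$ be a module over $\Kb(x)$ with vanishing curvatures. For every $s\in E$ and every line $C$ we have
\begin{align}\label{eq:ineq}
\nu_M(s)\le\sum_{t\in sC,\ t\neq s}\nu_M(t).
\end{align}
In particular, $\Sing(M)$ is empty or resonant.
\end{theorem}

\begin{proof}
We may assume that $s\in\Sing(M)$. Take $a_1,\ldots,a_m$ and $A$ as in Lemma \ref{lem:normal}, with $[a_1]=s$. The entries of $A$ and $A^{-1}$ are Laurent polynomials divided by powers of $\prod_i(x-a_i)$. Let $L$ be a sufficiently large number field, and denote reduction modulo a place $w$ of $L$ by a bar. For all but finitely many $w$ the points $\bar a_i$ are distinct and non-zero, and
\begin{align*}
\nu_{\bar a_i}(\bar A)=\nu_M([a_i]),\qquad \nu_a(\bar A)=0\quad\text{for all other }a\in k_w^\times .
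\end{align*}
A set of positive density meets a set of density one in infinitely many places. By Proposition \ref{prop:places} we can therefore choose $w$ such that, in addition, $\psi_w=I$, and $\bar a_i/\bar a_1\in\langle q\rangle$ if and only if $[a_i]\in sC$.

Write $\kappa=\kappa_w$. The equality $\psi_w=I$ reads
\begin{align*}
\bar A(x)^{-1}=\bar A(qx)\bar A(q^2x)\cdots\bar A(q^{\kappa-1}x).
\end{align*}
From \eqref{eq:nu} we obtain $\nu_{\bar a_1}(\bar A)\le\sum_{j=1}^{\kappa-1}\nu_{q^j\bar a_1}(\bar A)$. The points $q^j\bar a_1$ in this sum run once through $\bar a_1\langle q\rangle\setminus\{\bar a_1\}$. Hence the sum is the right-hand side of \eqref{eq:ineq}.
\end{proof}

\section{Systems with vanishing curvatures}\label{sec:proofs}

\subsection{Modules without singularities}

In this subsection, we treat irreducible modules with empty singular set. We first need to control the points $0$ and $\infty$. The next lemma is a special case of the regularity results of \cite{DV}, and we include a short proof. Let $\cO_0$ and $\cO_\infty$ be the local rings of $\Kb(x)$ at these two points.

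\begin{lemma}\label{lem:regular}
Let $M$ be an irreducible module over $\Kb(x)$ with vanishing curvatures. Then $M$ contains an $\cO_0$-lattice $\Lambda_0$ and an $\cO_\infty$-lattice $\Lambda_\infty$ with $\Sigma\Lambda_0=\Lambda_0$ and $\Sigma\Lambda_\infty=\Lambda_\infty$.
\end{lemma}

\begin{proof}
The substitution $(x,q)\mapsto(x^{-1},q^{-1})$ exchanges the two points, so it suffices to consider $0$. Let $r=\dim M$ and let $u\in M$ be non-zero. By irreducibility, $u,\Sigma u,\ldots,\Sigma^{r-1}u$ is a basis. Write $\Sigma^ru=\sum_{i<r}b_i\Sigma^iu$ and set
\begin{align*}
\mu=\min_{b_i\neq0}\frac{\ord_0b_i}{r-i}.
\end{align*}
Let $d=r!$ and $x=t^d$. Extend $\sigma$ by $t\mapsto q_1t$, where $q_1^d=q$, and put $\Sigma_1=t^{-d\mu}\Sigma$. Then $\Sigma_1^i=c_it^{-id\mu}\Sigma^i$, where $c_i$ is a power of $q_1$. Hence
\begin{align*}
\Sigma_1^ru=\sum_{i<r}\frac{c_r}{c_i}\,t^{-(r-i)d\mu}\,b_i\,\Sigma_1^iu .
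\end{align*}
The coefficients on the right have no pole at $t=0$, and at least one of them does not vanish there. Thus the matrix $B(t)$ of $\Sigma_1$ in the basis $(\Sigma_1^iu)_{i<r}$ is regular at $0$, and the companion matrix $B(0)$ is not nilpotent.

These properties persist modulo all but finitely many places. Choose such a place $w$ with $\psi_w=I$, and let $n$ be the order of $q_1$ modulo $w$. Since $\kappa_w$ divides $n$, the map $\Sigma^n$ reduces to the identity. Therefore
\begin{align*}
\bar B(t)\bar B(q_1t)\cdots\bar B(q_1^{n-1}t)=\bar c_n\,t^{-nd\mu}I .
\end{align*}
The left-hand side is regular at $t=0$, with value $\bar B(0)^n\neq0$. It follows that $\mu=0$ and that $B(0)$ is invertible. So we can take for $\Lambda_0$ the $\cO_0$-span of $u,\Sigma u,\ldots,\Sigma^{r-1}u$.
\end{proof}

\begin{proposition}\label{prop:nosing}
An irreducible module $M$ over $\Kb(x)$ with vanishing curvatures and $\Sing(M)=\emptyset$ is trivial of rank one.
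\end{proposition}

\begin{proof}
By Lemma \ref{lem:normal} there is a basis whose $\Kb[x,x^{-1}]$-span $\Lambda$ satisfies $\Sigma\Lambda=\Lambda$. With the lattices of Lemma \ref{lem:regular} we set
\begin{align*}
H_n=\Lambda\cap x^{-n}\Lambda_0\cap x^n\Lambda_\infty .
\end{align*}
The coordinates of the elements of $H_n$ are Laurent polynomials with bounded exponents. So $H_n$ is a finite-dimensional $\Kb$-vector space. It is stable under $\Sigma$, and it is non-zero for large $n$. Hence there are $u\neq0$ and $\lambda\in\Kb^\times$ with $\Sigma u=\lambda u$, and $u$ is a basis of $M$ by irreducibility.

In this basis the curvature at $w$ is $\lambda^{\kappa_w}$. Since $k_w^\times$ is cyclic, we have $\lambda\in\langle q\rangle$ modulo $w$ on a set of density one. By Proposition \ref{prop:places} the class $[\lambda]$ lies on every line. Two suitable lines meet only in the identity, so $\lambda=q^j$ for some integer $j$. The vector $x^{-j}u$ is fixed by $\Sigma$.
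\end{proof}

\subsection{The additive equation}\label{sec:additive}

In this subsection, we prove the local--global principle for the equation $g(qx)-g(x)=f(x)$. Here resonance does no harm, because the local invariants add up when orbits merge.

Every $f\in\Kb(x)$ has a unique finite expansion
\begin{align}\label{eq:partial}
f=\sum_{n\in\Z}c_nx^n+\sum_{a\in\Kb^\times}\sum_{k\ge1}\frac{c_{a,k}}{(1-x/a)^k}.
\end{align}
For $s\in E$ and $k\ge1$ we set $f_k(s)=\sum_{[a]=s}c_{a,k}$.

\begin{proposition}\label{prop:additive}
Let $L\supset K$ be a number field and $f\in L(x)$. Assume that
\begin{align}\label{eq:trace}
\sum_{j=0}^{\kappa_w-1}f(q^jx)\equiv0\pmod w
\end{align}
for a set of places $w$ of density one. Then all the functions $f_k$ vanish, and $f=\sigma(g)-g$ for some $g\in\Kb(x)$.
\end{proposition}

\begin{proof}
We may enlarge $L$. For all but finitely many $w$ we can reduce \eqref{eq:partial} term by term. The sum over $j$ sends $x^n$ to $\kappa_wx^n$ if $\kappa_w\mid n$, and to $0$ otherwise. It sends $(1-x/\bar a)^{-k}$ to the sum of $(1-x/b)^{-k}$ over $b\in\bar a\langle q\rangle$. The expansion \eqref{eq:partial} is unique over $k_w$ too, and $\kappa_w$ is invertible in $k_w$. Hence \eqref{eq:trace} implies
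\begin{align*}
c_0\equiv0,\qquad\sum_{a':\ \bar a'\in\bar a\langle q\rangle}c_{a',k}\equiv0\pmod w
\end{align*}
for every $k$ and every non-zero pole $a$ of $f$, where $a'$ runs over the non-zero poles.

The first congruence gives $c_0=0$. Let $C$ be a line. By Proposition \ref{prop:places}, for infinitely many $w$ the second congruence says that $\sum_{t\in[a]C}f_k(t)\equiv0$. So this algebraic number is zero. Lemma \ref{lem:radon} now shows that $f_k=0$.

Finally, the image of $\sigma-1$ contains $x^n$ for $n\neq0$. It also contains
\begin{align*}
(1-x/a)^{-k}-(1-x/(qa))^{-k}=(\sigma-1)(1-x/(qa))^{-k}.
\end{align*}
Since $c_0$ and all the $f_k$ vanish, it contains $f$.
\end{proof}

\begin{corollary}\label{cor:rankone}
A module of rank one over $\Kb(x)$ with vanishing curvatures is trivial.
\end{corollary}

\begin{proof}
Write $A=cx^m\prod_{a\neq0}(x-a)^{n_a}$. The logarithmic derivative of the equality $\psi_w=1$ is \eqref{eq:trace} for $f=xA'/A$. For this function we have $c_{a,1}=-n_a$. Hence the integers $n_a$ sum to zero over every class, which means that $\Sing(A)=\emptyset$. Now apply Proposition \ref{prop:nosing}.
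\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

We prove the following statement, which contains both.

\begin{theorem}\label{thm:general}
Let $M$ be a module over $\Kb(x)$ with vanishing curvatures. Assume that no composition factor of $M$ of rank at least two has a resonant singular set. Then $M$ is trivial.
\end{theorem}

\begin{proof}
Every composition factor has vanishing curvatures. A factor of rank at least two would have empty singular set by Theorem \ref{thm:ineq}, which contradicts Proposition \ref{prop:nosing}. So all factors have rank one, and they are trivial by Corollary \ref{cor:rankone}.

By induction on the rank $r$, there is a basis such that $e_1,\ldots,e_{r-1}$ are fixed by $\Sigma$ and
\begin{align*}
\Sigma e_r=e_r+\sum_{i<r}h_ie_i\qquad(h_i\in\Kb(x)).
\end{align*}
The entry $(i,r)$ of $\psi_w$ is the reduction of $\sum_{j<\kappa_w}h_i(q^jx)$. Proposition \ref{prop:additive} gives $g_i$ with $h_i=\sigma(g_i)-g_i$, and then $e_r-\sum_{i<r}g_ie_i$ is fixed by $\Sigma$.
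\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Let $M$ be the module over $\Kb(x)$ with matrix $A$. If $\Sing(A)$ is not resonant, then it is empty by Theorem \ref{thm:ineq}. By Remark \ref{rem:constructions} the same holds for every composition factor. If $A$ is triangular, then every composition factor has rank one. In both cases $M$ is trivial by Theorem \ref{thm:general}, and triviality descends to $K(x)$.
\end{proof}

\subsection{Scalar equations}

We regard \eqref{eq:scalar} as the system \eqref{eq:system} for the row vector $(y(x),\ldots,y(q^{r-1}x))$. Thus $A$ is a companion matrix, and $\det A=\pm a_0/a_r$.

\begin{corollary}\label{cor:scalar}
Let $S\subset E$ be the set of classes containing both a root of $a_0$ and a root of $a_r$. If $S$ has no resonant subset, then Conjecture \ref{conj} holds for \eqref{eq:scalar}. This is the case in particular if $\#S\le3$.
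\end{corollary}

\begin{proof}
Assume that the curvatures vanish. Then so do those of $\det A$, and Corollary \ref{cor:rankone} gives $\det A=\sigma(g)/g$ for some $g\in\Kb(x)^\times$. Hence every class contains as many roots of $a_0$ as of $a_r$, counted with multiplicity. The poles of $A$ and $A^{-1}$ are roots of $a_0a_r$, so $\Sing(A)\subset S$. The claim follows from Theorem \ref{main1} and Lemma \ref{lem:count}.
\end{proof}

\begin{example}\label{ex:hyp}
The basic hypergeometric series ${}_r\phi_{r-1}(\alpha_1,\ldots,\alpha_r;\beta_1,\ldots,\beta_{r-1};q,x)$ is annihilated by
\begin{align*}
(1-\sigma)\prod_{j=1}^{r-1}\Big(1-\frac{\beta_j}{q}\,\sigma\Big)-x\prod_{i=1}^r(1-\alpha_i\sigma).
\end{align*}
All coefficients of this operator have degree at most one in $x$, and the same is true in the confluent cases. The singular set therefore has at most two points. So Conjecture \ref{conj} holds for arbitrary parameters in $K$, and Theorem \ref{main3} applies as well. The coefficients of the $q$-Heun equation have degree at most two, so it is covered by Corollary \ref{cor:scalar}.
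\end{example}

\section{The generic Galois group}\label{sec:galois}

\subsection{Definitions}\label{sec:galdef}

In this subsection, we recall the generic Galois group, following \cite{Katz,DV}.

Let $M$ be a module over $K(x)$ with a fixed basis. A \emph{construction} of $M$ is a finite direct sum of modules $M^{\otimes a}\otimes(M^*)^{\otimes b}$ with $a,b\ge0$. The \emph{generic Galois group} $\Gal(M)$ is the algebraic subgroup of $\GL(M)$ over $K(x)$ which stabilizes every submodule of every construction. It acts on each subquotient $N$ of a construction. If $z\in N$ is fixed by $\Sigma$, then $(1,z)$ spans a submodule of $K(x)\oplus N$, so $z$ is fixed by $\Gal(M)$. In particular, $\Gal(M)$ acts trivially on $N$ if $N$ is trivial.

We reduce an algebraic subgroup $H\subset\GL(M)$ modulo $v$ by reducing a finite set of generators of its ideal. Two such sets give the same reduction for all but finitely many $v$. Algebraic groups in characteristic zero are reduced, so the ideal of a stabilizer of subspaces is generated by the equations expressing their stability. Subspaces are reduced in the same way, and any fixed finite computation in linear algebra commutes with reduction for all but finitely many $v$.

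\subsection{Proof of Theorem \ref{main3}}

The passage from a triviality criterion to a description of the Galois group follows the pattern of \cite{Katz,DV}. What matters here is that the criterion is needed only for subquotients of constructions of $M$.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $M$ be the module with matrix $A$. In this proof, statements about reductions are meant for all but finitely many $v$.

By noetherianity, $\Gal(M)$ is the stabilizer of finitely many submodules of constructions. The curvature $\psi_v$ is the reduction of a power of $\Sigma$, so it stabilizes their reductions. Hence the reduction of $\Gal(M)$ contains $\psi_v$.

Conversely, let $H$ be an algebraic subgroup whose reduction contains $\psi_v$. By Chevalley's theorem, $H$ is the stabilizer of a one-dimensional subspace $U$ of a construction $W$. The reduction of $U$ is stable under $\psi_v$. We must show that $\Gal(M)$ stabilizes $U$.

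Let $V=\sum_{i\in\Z}\Sigma^iU$. This is a submodule of $W$, and $V=\bigoplus_{i=0}^{d-1}\Sigma^iU$ with $d=\dim V$. Consider the $K(x)$-algebra
\begin{align*}
D=\{\varphi\in\End(V)\mid\varphi(\Sigma^iU)\subset\Sigma^iU\text{ for all }i\in\Z\}.
\end{align*}
It is a subalgebra of the diagonal matrices, so it is spanned by orthogonal idempotents $p_1,\ldots,p_m$ with sum $1$. Its commutant is $Z=\bigoplus_j\End(p_jV)$, and the commutant of $Z$ is $D$, also after extension of scalars. Conjugation by $\Sigma$ preserves $D$ and hence $Z$. Thus $Z$ is a submodule of $\End(V)=V\otimes V^*$.

The algebra $D$ is already defined by the conditions for finitely many $i$. Since $\psi_v$ commutes with $\Sigma$, it stabilizes the reductions of the corresponding spaces $\Sigma^iU$. So the restriction of $\psi_v$ to the reduction of $V$ lies in the reduction of $D$. The curvature of $\End(V)$ is conjugation by this restriction, and therefore $Z$ has vanishing curvatures.

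By Remark \ref{rem:constructions} we have $\Sing(Z)\subset\Sing(M)$, so $\Sing(Z)$ is not resonant. Theorem \ref{main1} shows that $Z$ is trivial. Hence the image of $\Gal(M)$ in $\GL(V)$ commutes with $Z$. It is therefore contained in the group of units of $D$, which stabilizes $U$.
\end{proof}

\subsection{B\'ezivin's conjecture revisited}

In this subsection, we state exactly what is not proved here. Theorems \ref{thm:ineq} and \ref{thm:general} give the following reduction.

\begin{corollary}
Conjecture \ref{conj} holds for a given $q$ over all number fields containing it if and only if there is no irreducible module over $\Kb(x)$ of rank at least two with vanishing curvatures. Such a module $M$ would have a resonant singular set, and it would satisfy
\begin{align*}
\nu_M(s)\le\sum_{t\neq s}\pi(t/s)\,\nu_M(t)\qquad(s\in E).
\end{align*}
\end{corollary}

\begin{proof}
An irreducible module of rank at least two is not trivial, so the equivalence follows from Theorem \ref{thm:general}. The singular set of $M$ is non-empty by Proposition \ref{prop:nosing}, and hence resonant. The inequality is the average of \eqref{eq:ineq} over the groups $C[N]$, for a sufficiently divisible $N$.
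\end{proof}

We close with two observations on the limits of the method. First, density one cannot be replaced by positive density in Theorems \ref{main1} and \ref{main2}. The equation with $A=(1-x)/(1+x)$ is not trivial, but $\psi_v=1$ whenever $\kappa_v$ is even.

Second, the smallest open case is the one in which the singular set is a coset of
\begin{align*}
E[2]=\{[1],[-1],[q^{1/2}],[-q^{1/2}]\}.
\end{align*}
Since $k_w^\times/\langle q\rangle$ is cyclic, each of these four classes merges with another one at every place of good reduction. Whether the corresponding poles cancel in $\psi_w$ depends on the long product of matrices standing between them, and we have no control over this product.

\begin{thebibliography}{ABvH06}

\bibitem[ABvH06]{ABvH}
S.~A. Abramov, M.~A. Barkatou and M.~van Hoeij, \emph{Apparent singularities of linear difference equations with polynomial coefficients}, Appl. Algebra Engrg. Comm. Comput. \textbf{17} (2006), 117--133.

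\bibitem[AB06]{AB}
D.~Arinkin and A.~Borodin, \emph{Moduli spaces of $d$-connections and difference Painlev\'e equations}, Duke Math. J. \textbf{134} (2006), 515--556.

\bibitem[B\'ez91]{Bez}
J.-P. B\'ezivin, \emph{Les suites $q$-r\'ecurrentes lin\'eaires}, Compositio Math. \textbf{80} (1991), 285--307.

\bibitem[CS12]{CS}
S.~Chen and M.~F. Singer, \emph{Residues and telescopers for bivariate rational functions}, Adv. in Appl. Math. \textbf{49} (2012), 111--133.

\bibitem[CvH06]{CvH}
T.~Cluzeau and M.~van Hoeij, \emph{Computing hypergeometric solutions of linear recurrence equations}, Appl. Algebra Engrg. Comm. Comput. \textbf{17} (2006), 83--115.

\bibitem[DV02]{DV}
L.~Di Vizio, \emph{Arithmetic theory of $q$-difference equations. The $q$-analogue of Grothendieck--Katz's conjecture on $p$-curvatures}, Invent. Math. \textbf{150} (2002), 517--578.

\bibitem[DVH22]{DVH}
L.~Di Vizio and C.~Hardouin, \emph{Intrinsic approach to Galois theory of $q$-difference equations}, Mem. Amer. Math. Soc. \textbf{279} (2022), no.~1376.

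\bibitem[vH99]{vH}
M.~van Hoeij, \emph{Finite singularities and hypergeometric solutions of linear recurrence equations}, J. Pure Appl. Algebra \textbf{139} (1999), 109--131.

\bibitem[Kat82]{Katz}
N.~M. Katz, \emph{A conjecture in the arithmetic theory of differential equations}, Bull. Soc. Math. France \textbf{110} (1982), 203--239.

\bibitem[Per09]{Per}
A.~Perucca, \emph{Prescribing valuations of the order of a point in the reductions of abelian varieties and tori}, J. Number Theory \textbf{129} (2009), 469--476.

\bibitem[PS19]{PS}
A.~Perucca and P.~Sgobba, \emph{Kummer theory for number fields and the reductions of algebraic numbers}, Int. J. Number Theory \textbf{15} (2019), 1617--1633.

\bibitem[Sch75]{Sch}
A.~Schinzel, \emph{On power residues and exponential congruences}, Acta Arith. \textbf{27} (1975), 397--420.

\end{thebibliography}

\end{document}
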